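\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{citetheorem}{Theorem}
\renewcommand{\thecitetheorem}{\Alph{citetheorem}}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Db}{\overline{\mathbb{D}}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
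\DeclareMathOperator{\Area}{Area}

\title{\bf The conformal scaling limit of Boltzmann quadrangulations decorated by a dilute $O(n)$ loop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider critical Boltzmann quadrangulations with a boundary, decorated by a rigid $O(n)$ loop model with $n\in(0,2)$, in the dilute phase. We prove that after Riemann uniformization they converge to the $\gamma$-Liouville quantum gravity disk together with an independent nested $\mathrm{CLE}_\kappa$, where
$$\kappa=\gamma^2\in(8/3,4)\qquad\text{and}\qquad n=-2\cos(4\pi/\kappa).$$
The convergence holds jointly for the volume measure, the boundary measure and all the loops parametrized by length. The proof uses no encoding by a pair of trees. Its main ingredients are a reverse H\"older inequality for the capacities of boundary arcs, and a Markovian exploration of the conformal loop ensemble whose trunks are negligible for the Dirichlet energy.
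\end{abstract}

\section{Introduction}

Our starting point is the theorem of Chen, Curien \& Maillard \cite{CCM} that the perimeters of the nested loops of a critical $O(n)$-decorated quadrangulation converge to an explicit multiplicative cascade. The same cascade gives the lengths of the loops of a conformal loop ensemble (CLE) drawn on a Liouville quantum gravity disk \cite{MSW22,ACSW}. This agrees with the conjecture, recalled in the introduction of \cite{CCM}, that the whole decorated quadrangulation converges to the decorated quantum disk. The cascade, however, records neither the positions of the loops nor their shapes. We prove the conjecture in the dilute phase, for the embedding given by the uniformization theorem. We begin by describing the two objects.

\paragraph{The loop model and its Riemann surface.}
A rigid loop configuration on a rooted quadrangulation with a boundary is a family of disjoint simple cycles of the dual map which avoid the external face and cross each visited face through opposite edges. Give weight $g$ to each unvisited inner face, $h$ to each visited face and $n$ to each loop. Let $Z_p$ be the total weight of the decorated quadrangulations of perimeter $2p$, with $Z_0=1$, and let $M_p$ be sampled proportionally to its weight.

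Throughout, $n\in(0,2)$ and $(n;g,h)$ is \emph{non-generic critical and dilute}, that is, \cite[Definition~1]{CCM} holds with $\alpha=\frac32+\frac1\pi\arccos\frac n2$. See \cite{BBG,Bud18} for the phase diagram. We put $\beta=\alpha-\frac12$. For some $C>0$ we then have
\begin{equation}\label{eq:Z}
Z_p\sim C\,h^{-p}p^{-\beta-1},\qquad \beta\in(1,\tfrac32),\qquad \tfrac n2=\cos\pi(\beta-1).
\end{equation}

Make each inner face of $M_p$ a unit square, and glue along the contour of the external face a flat cylinder of circumference $2p$ and height $\frac12$, the \emph{collar}. The result $S_p$ is a closed topological disk, and its conformal structure extends across the vertices. The squares visited by a loop form a \emph{ring}, and we draw the loop along the middle of its ring. The inside of a loop of length $2k$ is then a copy of $S_k$. Choose three independent uniform points on $\partial S_p$, and let
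$$\psi_p:S_p\to\Db$$
be the conformal map onto the closed unit disk which sends the first point to $1$ and the other two to the other cube roots of unity.

\paragraph{The continuous limit.}
Let $\kappa=4/\beta$ and $\gamma=\sqrt\kappa$. Let $\Phi$ be the field of the $\gamma$-quantum disk of unit perimeter, embedded in $\D$ in the same way by three independent points sampled from its boundary length. We write $\mu$ for its area measure and $\nu$ for quantum length. Let $\Gamma$ be an independent nested $\mathrm{CLE}_\kappa$ in $\D$. Our main result is:

\begin{theorem}[Conformal scaling limit]\label{th:main}
There are a constant $\mathsf a>0$ and a coupling of $(M_p,\psi_p)_{p\ge1}$ with $(\Phi,\Gamma)$ such that the following convergences hold in probability as $p\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item The measure $p^{-2}\sum_v\delta_{\psi_p(v)}$, the sum being over the vertices of $M_p$, converges weakly to $\mathsf a\mu$.
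\item The image by $\psi_p$ of the uniform probability measure on $\partial S_p$ converges weakly to $\nu|_{\partial\D}$.
\item Each $\cL\in\Gamma$ corresponds, with probability tending to one, to a loop $\cL_p$ of $M_p$ of the same generation. Its length divided by $2p$ converges to $\nu(\cL)$, and $\psi_p(\cL_p)\to\cL$ uniformly when both loops are parametrized proportionally to length. For every $\eta>0$, with probability tending to one, all loops of $M_p$ whose image has diameter larger than $\eta$ correspond to loops of $\Gamma$ of diameter larger than $\eta/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n=1$ the limit is the $\sqrt3$-quantum disk with $\mathrm{CLE}_3$, the expected limit of Ising-decorated maps. The theorem does not cover the dense phase, and the inequality $\beta>1$ is used in an essential way in Lemma~\ref{lem:drift} and Proposition~\ref{prop:tails}. We make no claim about graph distances.
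\end{remark}

The proof compares Dirichlet energies on $S_p$ and on the quantum disk. The comparison involves a number $C_p$, the largest expected capacity of a boundary arc of length at most $p$, which is shown to be bounded only at the very end. There are three parts.

\paragraph{Capacities of boundary arcs.}
We first show that $C_p$ is not carried by rare events: the moments of these capacities are controlled by the typical size of an energy (Section~\ref{sec:cap}). For this we try, at many successive scales, to surround a boundary arc by a finite chain of independent Boltzmann maps. The probability that all attempts fail decays with an exponent larger than one, which allows a union bound along the boundary.

\paragraph{An exploration with negligible trunks.}
The peeling process cuts $M_p$ into independent smaller maps. The exploration of Miller, Sheffield \& Werner \cite{MSW22} cuts the quantum disk into independent smaller quantum disks according to the same pattern. The difficulty is that the pieces accumulate along a fractal self-touching curve, the trunk, across which we know nothing about the discrete conformal structure. In Section~\ref{sec:explo} we restart the exploration very often, in such a way that the trunks form small disjoint clusters. We prove that any smooth function can be made locally constant near them at a vanishing cost in energy.

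\paragraph{From energies to conformal maps.}
Such a function varies on finitely many pieces only, so it can be carried over to $S_p$. After averaging it over the continuous pieces, a duality argument shows that its energy is multiplied by at most a constant times $C_p$, however fine the decomposition (Section~\ref{sec:comp}). In Section~\ref{sec:conv} we use the independence of the interiors of the loops to show that no direction is preferred in the limit. This forces $C_p$ to be bounded, and then identifies the limit of $\psi_p$.

\paragraph{Related works.}
For the rigid model, the cascade of \cite{CCM} was complemented by the peeling analysis of Budd \cite{Bud18} and by the scaling limit of the volume, due to A\"id\'ekon, Da Silva \& Hu \cite{ADH}. The gasket is studied in \cite{BBCK,CMR}. None of these results concerns an embedding. The idea of approaching the conformal structure of a map through peeling appears in \cite{Cur15}.

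Convergence to Liouville quantum gravity under a discrete conformal embedding is known for mated-CRT maps \cite{GMS}, for uniform triangulations under the Cardy embedding \cite{HS}, for tree-weighted maps \cite{Hol,HY} and for Fortuin--Kasteleyn maps \cite{OA1,OA2}. The last two works are the closest to ours. They also treat graph distances, and their limiting loops have $\kappa\in[4,8)$. All these models have an encoding by a pair of trees, such as that of \cite{She}, and we know of none for the dilute $O(n)$ model. To our knowledge, Theorem~\ref{th:main} is the first convergence of conformally embedded random maps to a CLE with $\kappa<4$. The scheme of Section~\ref{sec:conv}, in which reciprocity of extremal lengths, locality and rotation invariance exclude first degeneracy and then anisotropy, is that of \cite{OA1}; see also \cite{IM}. There the necessary estimates come from the encoding. Here they come from Sections~\ref{sec:cap}--\ref{sec:comp}.

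\paragraph{Conventions.}
We fix $q\in(1,\beta)$ and $b\in(\beta-\frac12,1)$, and put $q'=2q/(q+1)>1$. The letters $K$ and $c$ denote large and small positive constants which depend only on the model and on these choices. They may change from line to line, and further dependences are shown by subscripts.

\section{Discrete and continuous explorations}\label{sec:prelim}

This section describes the elementary exploration step in both settings, and explains how to extend a function from the explored part of a map to the whole surface.

\subsection{Energies of boundary functions}

We write $\En(F;U)=\int_U|\nabla F|^2$, and $\En(F)$ when $U$ is the whole surface. Let $S$ be a surface conformally equivalent to $\D$ whose boundary, in the sense of prime ends, carries a length coordinate in $\mathbb R/\ell\mathbb Z$. For $f$ continuous on $\partial S$, let $\En_S(f)$ be the energy of its harmonic extension. Douglas' formula reads
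\begin{equation}\label{eq:douglas}
\En_S(f)=\frac12\iint|f(x)-f(y)|^2H_S(\dd x,\dd y),
\end{equation}
where $H_S$ becomes $|\dd z||\dd w|/(\pi|z-w|^2)$ when $S$ is mapped to $\D$. If $f$ and $\varphi$ are real and $\varphi$ is Lipschitz, then Stokes' formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:pairing}
\Big(\int_{\partial S}f\,\dd\varphi\Big)^2\le\En_S(f)\,\En_S(\varphi).
\end{equation}
The left-hand side does not depend on the conformal structure. We also use the $H^{1/2}$ seminorm in the \emph{length} coordinate,
$$\|f\|^2=\sum_k|k||\hat f(k)|^2\asymp\iint\frac{|f(x)-f(y)|^2}{|x-y|^2}\,\dd x\,\dd y .$$

Let $\capa_S(I,J)$ be the least energy of a function equal to $1$ on $I$ and to $0$ on $J$. It is subadditive in $I$, and $H_S(I,J)\le\capa_S(I,J)$ by \eqref{eq:douglas}. For an arc $I$, let $kI$ be the concentric arc of length $k|I|$. When $|I|\le\ell/4$ we put
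$$X_S(I)=\capa_S(I,\partial S\setminus3I),\qquad\text{and}\qquad C_j=1+\sup\{\E X_{S_p}(I):p\ge1,\ |I|\le j\}.$$
Functions supported in the collar show that $X_{S_p}(I)\le K(1+|I|)$. So $C_j$ is finite and non-decreasing, and $C_{Nj}\le(N+1)C_j$ by subadditivity.

The sets $I\times(8I\setminus3I)$, for dyadic arcs $I$ with $|I|\le\ell/8$, cover the complement of the diagonal. With $\ee(x)=e^{2\pi ix/\ell}$, formula \eqref{eq:douglas} therefore gives
\begin{equation}\label{eq:e}
\En_S(f)\le K(\ell\Lip f)^2\,\En_S(\ee),\qquad \En_S(\ee)\le K\sum_{I\text{ dyadic}}(|I|/\ell)^2X_S(I).
\end{equation}

\begin{lemma}\label{lem:half}
Let $S$ be $S_p$ or a quantum disk, let $m\in[1,2]$ and let $A\ge1$. If $\|X_S(I)\|_{L^m}\le A$ for all $I$, then for every deterministic $f$,
$$\|\En_S(f)\|_{L^{2m/(m+1)}}\le KA\|f\|^2 .$$
\end{lemma}

\begin{proof}
For all $s$ we have $\E H_S(\dd x,\{y:|y-x|\ge s\})\le KA\,\dd x/s$. For the quantum disk this follows from $H_S(I,\partial S\setminus3I)\le X_S(I)$ and rotation invariance. For $S_p$, invariance under integer rotations gives the bound after integration over unit arcs, and the boundary Harnack inequality in the flat collar makes it pointwise. For $s\le10$ the collar gives it deterministically.

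Let $I'=8I\setminus3I$ and let $f_I$ be the mean of $f$ on $8I$. By Cauchy--Schwarz, the contribution of $I\times I'$ to \eqref{eq:douglas} is at most
$$X_S(I)^{1/2}\Big(\iint_{I\times I'}|f(x)-f(y)|^4\,\dd H_S\Big)^{1/2}.$$
By H\"older's inequality and the bound on the marginals, its norm is at most
$$KA\Big(\frac1{|I|}\int_{8I}|f-f_I|^4\Big)^{1/2}\le\frac{KA}{|I|^{1/2}}\iint_{8I\times8I}\frac{|f(x)-f(y)|^2}{|x-y|^{3/2}}\,\dd x\,\dd y,$$
where we used the embedding $H^{1/4}\subset L^4$. Summing over $I$ gives the result.
\end{proof}

\subsection{Quantum disks}

The field $\Phi$ can be obtained as follows \cite{Cer}. Add $-\gamma\log|z^3-1|$ to a free-boundary Gaussian free field with mean zero on $\partial\D$, weight its law by $\nu(\partial\D)^{\beta-2}$, and subtract $\frac2\gamma\log\nu(\partial\D)$. The \emph{decorated quantum disk} of perimeter $\ell$ is $(\D,\Phi+\frac2\gamma\log\ell,\Gamma)$ modulo conformal maps, with an origin for the length coordinate sampled from $\nu$. We use the following known facts.

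\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} If $\overline U\subset\D$, then given $\Phi$ outside $U$, the field in $U$ is a zero-boundary Gaussian free field plus a harmonic function. This is clear from the construction.
\item\label{Q2} The area of the disk of perimeter $\ell$ has the law of $\ell^2\mu(\D)$, and $\E\mu(\D)^q<\infty$ \cite{AG}.
\item\label{Q3} There are random variables $W\ge2$ and $V$, with $\E W^c<\infty$ and $\E V^q<\infty$, such that for all arcs $J\subset\partial\D$ of Euclidean length $t$ and all balls $B$ of radius $t\le1$ centered in $\Db$,
$$t^{1/c}/W\le\nu(J)\le Wt^c,\qquad t^{1/c}/W\le\mu(B)\le Vt^c .$$
With $W$ in place of $V$, these are the standard H\"older bounds for multiplicative chaos, which follow from its positive and negative moments \cite{BP}. To get $V$, interpolate with $\mu(B)\le\mu(\D)$, which has all moments of order less than $\beta$.
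\item\label{Q4} Given the lengths of the outermost loops, their interiors are independent decorated quantum disks \cite[Theorem~1.1]{MSW22}.
\item\label{Q5} The loops of $\Gamma$ are simple and disjoint, and finitely many have diameter above any given positive number \cite{SW}. The $t$-neighborhood of the set of points surrounded by no loop of generation $k$ has expected Lebesgue measure at most $K_kt^c$ \cite{SSW}.
\end{enumerate}
The outermost loops surround all the mass of $\mu$. Hence \ref{Q2} and \ref{Q4} give $\E\sum\nu(\cL)^2=1$ and $\E\sum\nu(\cL)^{2q}<1$, the sums being over these loops. In particular, for each $\lambda>0$, the expected number of loops of $\Gamma$ of length at least $\lambda$ is finite.

\begin{lemma}\label{lem:ramp}
Let $S$ be a quantum disk of perimeter $\ell$. If $f:\partial S\to[0,1]$ has total variation at most $m$, then $\En_S(f)\le Km\log\big(W(1+\ell\Lip f)\big)$.
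\end{lemma}

\begin{proof}
In the Euclidean coordinate on $\partial\D$ we have $|f(x+s)-f(x)|\le1\wedge(\ell\Lip(f)Ws^c)$ and $\int|f(x+s)-f(x)|\,\dd x\le ms$. Insert these bounds in \eqref{eq:douglas}.
\end{proof}

\subsection{Rounds in the continuum}

Take a decorated quantum disk of perimeter $\ell$, a boundary point $x$ specified by its length coordinate, and the opposite point as a target. The symmetric conformal percolation interface of \cite{MSW17} is a continuous curve from $x$ to the target, called the \emph{trunk}, which enters no loop. Its conditional law depends only on the loops and on its endpoints, and is conformally invariant. A loop is \emph{discovered}, all at once, when the trunk first touches it.

Remove the trunk up to time $t$ and the discovered loops. The remaining components are called \emph{cells}. They are the interiors of the discovered loops, the \emph{hole} which has the target on its boundary, and the \emph{bubbles} which have been cut off from the hole. Let $L_t$ and $R_t$ be the changes in the lengths of the left and right sides of the hole.

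We call \emph{stable pair} a pair of independent centered $\beta$-stable processes with L\'evy measure
$$\Pi(\dd z)=\big(\tfrac n2\mathbf 1_{z>0}+\mathbf 1_{z<0}\big)|z|^{-\beta-1}\dd z .$$

\begin{citetheorem}[{\cite[Theorems~1.2 and~1.5, Section~5]{MSW22}; see also \cite{HL}}]\label{th:msw}
Parametrize the trunk by a suitable multiple of its quantum length, and stop it at a stopping time $\tau$ of $(L,R)$ before it reaches the target.
\begin{enumerate}[label=(\alph*)]
\item The law of the stopped process $(L,R)$ has density $\big(\ell/(\ell+L_\tau+R_\tau)\big)^{\beta+1}$ with respect to that of the stable pair, restricted to the paths which stay above $-\ell/2$.
\item A positive jump of $L$ inserts a discovered loop in the left side of the hole, next to the tip. A negative jump turns the arc of that side next to the tip into the boundary of a bubble. The point at height $y$ of the left side is touched by the trunk only when $L$, or its left limit, equals $y$. The same holds for $R$.
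\item Given the stopped process, the cells are independent decorated quantum disks.
\end{enumerate}
\end{citetheorem}

Fix $\eta_0\in(0,\frac1{10})$, small enough for Lemma~\ref{lem:drift} below. Choose a boundary arc of length $r\le\ell/8$, called the \emph{window}. A \emph{round} is the exploration started from the middle of the window and stopped at
$$\tau=\inf\{t:|L_t|\vee|R_t|>\eta_0r\}.$$
Outside the window, the trunk touches the old boundary in at most one point. This happens when the last jump takes $L$ or $R$ below $-r/2$, and we then say that the round \emph{lands} at that point. The rest of the window and the newly created boundary form an arc of the new hole, the \emph{next window}, of length
$$r'=(r/2+L_\tau)_++(r/2+R_\tau)_+\ \ge\ r/4 .$$

For a round, the density in (a) is at most $K$, and it tends to $1$ as $r/\ell\to0$. Moreover $\tau/r^\beta$ has exponential tails. The compensation formula then gives the following estimates.
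\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The last jump has size at least $y$ with probability at most $K(r/y)^\beta$. The landing point has a density bounded by $K/r$.
\item\label{R2} For $r\le y\le\ell/8$, the round lands on a prescribed side at a distance in $[y,2y]$ from its starting point with probability at least $c(r/y)^\beta$. For $r\le y\le4\ell$, it discovers a loop of length in $[y,2y]$ with probability at least $c(r/y)^\beta$.
\end{enumerate}

The next lemma says that windows tend to grow.

\begin{lemma}\label{lem:drift}
If $\eta_0$ and then $r/\ell$ are small enough, $\E\log(r'/r)\ge c$.
\end{lemma}

\begin{proof}
It suffices to treat the stable pair with $r=1$. Apply its generator to the function $\log\big((\frac12+x)_++(\frac12+y)_+\big)$. The result is continuous near the origin, where it equals $2m$ with
$$m=\int\big[\log\big(1+z\vee(-\tfrac12)\big)-z\big]\,\Pi(\dd z).$$
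By Dynkin's formula we only need $m>0$. Put $a=\beta-1$. Integration by parts and \eqref{eq:Z} give
$$\beta m=-\cos(\pi a)\int_0^\infty\frac{z^{-a}}{1+z}\,\dd z-\int_0^{1/2}\frac{z^{-a}}{1-z}\,\dd z+\int_{1/2}^\infty z^{-1-a}\,\dd z .$$
The first term equals $-\pi\cot\pi a=\mathrm{p.v.}\int_0^\infty\frac{z^{-a}}{1-z}\,\dd z$. Therefore
\[
\beta m=\mathrm{p.v.}\!\int_{1/2}^\infty\frac{z^{-1-a}}{1-z}\,\dd z=\mathrm{p.v.}\!\int_0^2\frac{u^a}{u-1}\,\dd u=\int_0^1\frac{(1+t)^a-(1-t)^a}t\,\dd t>0.\qedhere
\]
\end{proof}

Since $\beta<\frac32$, trunks touch only a thin part of the boundary of each cell.

\begin{lemma}\label{lem:thin}
Consider a round with $r\le1$, and let $\delta\in(0,\frac12)$. Outside an event of probability $K\delta$, the following holds for the disk in which the round is performed and for every cell it creates. The boundary points lying on the trunk can be covered by $\delta^{-b}$ arcs of length $\delta$.
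\end{lemma}

\begin{proof}
We may work with the stable pair and assume $\tau\le t_0:=\log^2\delta$. By Theorem~\ref{th:msw}(b), it suffices to cover the sets $\{\inf_{[t,s]}L:t\le s\}$ and $\{\inf_{[s,t]}L:s\le t\le t_0\}$ for all $s\le t_0$. For fixed $s$ these are, up to isometry and time reversal, ranges of the running supremum of $L$ and of $-L$.

The positivity parameter $\rho$ of $L$ satisfies $\sin(\pi\beta\rho)/\sin(\pi\beta(1-\rho))=n/2$, so that
\begin{equation}\label{eq:rho}
\beta\rho=\beta-\tfrac12,\qquad\beta(1-\rho)=\tfrac12 .
\end{equation}
Hence the time needed by either supremum to increase by $\delta$ exceeds $t_0$ with probability at least $c(\delta^\beta/t_0)^\rho$ \cite[Chapter~VIII]{Ber}. So each covering number is dominated by a geometric variable with mean $Kt_0\delta^{1/2-\beta}$. Take a union bound over $s\in\delta^\beta\mathbb Z$. For other values of $s$ we must add the range of $L$ over a time interval of length $\delta^\beta$, whose covering number has exponential tails uniformly in $\delta$.
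\end{proof}

\subsection{Rounds in the discrete model}

We use the edge peeling of the gasket \cite{Bud16,Bud18,Cur23}. The \emph{explored surface} consists of the collar and of the unvisited squares and rings discovered so far. Its unfilled faces are again called cells. Their boundaries are disjoint simple cycles, and conditionally on the exploration they are filled by independent maps $M_k$ of the appropriate perimeters. For a discrete cell $D$, we write $\En_D$ for $\En_{S_k}$, where $S_k$ is the surface of its filling.

Put $g_i=g\mathbf 1_{i=2}+nh^{2i}Z_i$. In a hole of perimeter $2k$, fix a target vertex and peel an edge, the tip. There are two possibilities.
\begin{itemize}
\item With probability $g_iZ_{k+i-1}/Z_k$ we discover a face of degree $2i$ of the gasket, which is a ring or an unvisited square. The new tip is its leftmost or rightmost free edge, according to a fair coin.
\item With probability $Z_iZ_{k-i-1}/Z_k$ the tip is glued to the edge separated from it by $2i$ edges on a given side, which cuts off a bubble. The new tip is the next edge on that side.
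\end{itemize}
Let $w(k)=h^kZ_k$, and define $\varrho(i-1)=g_ih^{1-i}$ for $i\ge1$ and $\varrho(-i-1)=2Z_ih^{i+1}$ for $i\ge0$. By criticality, $\varrho$ is the step law of an oscillating random walk \cite[Chapter~5]{Cur23}. By \eqref{eq:Z} it is centered, with $\varrho(-i)\sim C'i^{-\beta-1}$ and $\varrho(i)\sim\frac n2C'i^{-\beta-1}$. Consider the walk which at each step moves a uniformly chosen coordinate by twice a $\varrho$-distributed amount. Until the target is reached, the law of the discrete process $(L,R)$ has density $w(k_t)/w(k_0)$ with respect to this walk, where $2k_t$ is the perimeter of the hole. Discrete rounds are defined as before. Their density is again bounded, so the first bound in \ref{R1} holds for them.

\begin{lemma}\label{lem:round}
Suppose $k_p/p\to\ell\in(0,\infty]$, where $\ell=\infty$ stands for the stable pair. A round with window $2pr$ in $M_{k_p}$ can be coupled with a continuous round with window $r$ so that the rescaled stopped processes $(L,R)/2p$ converge in probability for the Skorokhod topology. Moreover, each continuous loop of length $y$ corresponds, with probability tending to one, to a discrete loop of length exactly $2\lfloor py\rfloor$.
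\end{lemma}

\begin{proof}
First couple the walk, run in continuous time, with the stable pair. For fixed $\sigma>0$, the rings of half-length at least $\sigma p$ arrive as a Poisson process. By \eqref{eq:Z}, its intensity differs by $o(1)$ in total variation from the image of $\Pi|_{[\sigma,\infty)}$ by $y\mapsto\lfloor py\rfloor$. So these jumps can be matched exactly. The rest of the walk is independent and converges in law. Let $\sigma\to0$ slowly.

The stopping rule is almost surely continuous at the stable pair. Hence the two densities are bounded and their difference tends to $0$ in probability. Weight the coupling by the smaller density, and complete it arbitrarily.
\end{proof}

We will couple finitely many successive rounds in this way, each conditionally on the previous ones. Consider a closed arc of a loop, or of the outer boundary, which no trunk touches from a given side. In each round it either stays in the hole or is swallowed by a single jump, and this is expressed by strict inequalities on $(L,R)$. We obtain:
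\begin{enumerate}[label=(S)]
\item\label{S} With probability tending to one, the corresponding stretch of the discrete ring borders, on that side, the corresponding discrete cell. Its rescaled coordinates on the ring and on the cell converge.
\end{enumerate}

\subsection{Extending functions to the unexplored cells}

A \emph{datum of scale $j$ and complexity $N$} is a continuous real function $G$ on the explored surface with the following properties.
\begin{itemize}
\item It is constant on each unvisited square. On each ring and on the collar it depends only on the length coordinate.
\item Its first two derivatives are bounded by $N/j$ and $N/j^2$. They vanish outside $N$ stretches of length at most $Nj$, and within distance $2$ of the ends of these stretches.
\item On each side (the inner side for the collar), each stretch borders a single cell, whose perimeter lies in $[j/N,Nj]$.
\end{itemize}
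We write $f_D$ for the restriction of $G$ to $\partial D$. The \emph{thickening} of a cell $D$ is the union of its filling and of the points of the explored surface at $\ell^\infty$-distance at most $\frac14$ from $\partial D$. Thickenings are disjoint closed disks.

\begin{lemma}\label{lem:fill}
Fix $N$. Perform at most $N$ discrete rounds with windows at most $Nj$. Let $G$ be a datum of scale $j$ and complexity $N$, conditionally independent of the fillings. There is a continuous function $F$ on the whole surface, equal to $G$ outside the thickenings and with values in the range of $f_D$ on the thickening of $D$, such that
$$\En(F)\le K\sum_D\En_D(f_D)+\Delta,$$
where $\Delta/C_j\to0$ in probability as $j\to\infty$, uniformly in all the other choices.
\end{lemma}

\begin{proof}
The energy of $G$ is $O_N(1/j)$, and we extend $G$ by a constant to each cell on which $f_D$ is constant. Let $D$ be one of the at most $2N$ other cells. For a vertex $v$ of $\partial D$, let $d(v)\pi/2$ be the angle of the explored surface at $v$. By rescaling angles around the vertices, we get a homeomorphism from the thickening of $D$ onto the surface of its filling. It is the identity on the filling, it is affine along the stretches, and it is $Kd(v)$-quasiconformal over the unit piece of collar centered at $v$. We pull back the harmonic extension of $f_D$. If $e_v(f)$ denotes the energy of the harmonic extension of $f$ in that piece of collar, the pull-back has energy at most
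$$K\En_D(f_D)+K\sum_{v:\,d(v)>2}d(v)\,e_v(f_D).$$

By rotation invariance, $\E e_v(\ee^k)$ does not depend on $v$. So it is at most $K_NC_j|k|/j$, by Lemma~\ref{lem:half} with $m=1$. Since $f\mapsto(\E e_v(f))^{1/2}$ is a seminorm,
$$\E e_v(f_D)\le\frac{K_NC_j}j\Big(\sum_k|\hat f_D(k)||k|^{1/2}\Big)^2\le\frac{K_NC_j}j,$$
where the expectations are over the filling.

It remains to show that $\sum_{v:\,d(v)>2}d(v)=o(j)$ in probability. A vertex gains corners only when it is an endpoint of the tip or is merged with one. So the sum is at most $K$ times the number of steps at which an endpoint of the tip ends up on $\partial D$. The left endpoint at step $t$ stays in the hole exactly until $L$ goes below $L_t$. Thus, in each round and for each side, we need to count the $t\le s$ with $L_t=\min_{[t,s]}L$, for one random $s$. With probability tending to one the round has at most $j^\beta\log j$ steps. For the walk and for fixed $s$, time reversal turns this count into the number of weak ascending ladder epochs up to $s$. The first ladder epoch has tail $t^{-\rho+o(1)}$. By \eqref{eq:rho}, the count exceeds $j^b$ with probability at most $\exp(-j^c)$ for large $j$, and a union bound over $s$ concludes.
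\end{proof}

\section{Capacities of boundary arcs}\label{sec:cap}

The goal of this section is the following bound of moments in terms of quantiles.

\begin{proposition}\label{prop:tails}
There is $u>0$ with the following property. If $t,j\ge1$ satisfy $\P(\En_{S_k}(\ee)>t)\le u$ for all $k\le j$, then $\|X_{S_p}(I)\|_{L^q}\le Kt$ for all $p$ and all arcs with $|I|\le j$.
\end{proposition}

\subsection{Surrounding an arc}

Suppose that an exploration of $M_p$ has produced a hole, and a closed arc $B$ of its boundary whose complement is an untouched arc of the boundary of $M_p$. Let $B^\circ$ be the rest of the boundary of $M_p$, and let $s$ be an upper bound for $|B|$ and $|B^\circ|$.

To \emph{sweep} an arc is to perform rounds in the hole until the whole arc has been swallowed. Each of these rounds has as window the arc of length $s$ just to the left of what remains. An \emph{attempt} consists of two sweeps. We first sweep $B$, and call $B_1$ the smallest arc of the new hole which can play the role of $B$. We then sweep $B_1$ extended by $s$ on both sides. Afterwards we can replace $s$ by
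$$s'=3s+\sum_{\text{rounds}}\big(2s+|\text{last jump}|\big).$$

An attempt comes with a function $G$. Start with the value $1$ on everything explored by the end of the first sweep, except on the collar. There, use a function which equals $1$ along $B_1^\circ$ and drops to $0$ within the two extensions. Then lower the function to $0$ in a small neighborhood of each landing point of the second sweep, on the ring or collar carrying this point. Finally put $G=0$ on everything discovered in the second sweep. The windows of the second sweep lie where $G=0$. So $G$ is a datum, provided that each of these landing points is well inside a stretch of the boundary which runs along a single ring or along the collar. It equals $1$ on $B^\circ$, and it vanishes on the boundary of the final hole. It varies only on the boundaries of loops discovered in the first sweep and of bubbles cut off in the second.

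Fix $\theta\in(q,\beta)$. Given $N$, we interrupt the attempt as soon as the running value of $s'$ exceeds $Ns$, so that it has at most $N$ rounds. It is \emph{regular} if it is not interrupted and $G$ can be chosen of scale $s$ and complexity $N$. Given $\eta>0$, it is \emph{successful} if moreover the extension of $G$ given by Lemma~\ref{lem:fill} has energy at most $K_Nt+\eta C_j$.

\begin{lemma}\label{lem:attempt}
There are $N$, $u>0$ and $A_0\ge N$, and for each $\eta>0$ a number $A_\eta$, such that the following holds under the assumption of Proposition~\ref{prop:tails}. If $A_\eta\le s\le(j\wedge p)/A_0$, then conditionally on the past,
$$\E\big[(s'/s)^\theta;\ \text{the attempt fails}\big]\le1 .$$
\end{lemma}

\begin{proof}
Consider first the uninterrupted attempt for the stable pair. By \ref{R2}, each round swallows a length $s$ of the swept arc, or all that remains of it, with probability at least $c$. So the number of rounds in the first sweep has exponential tails. Given the first sweep, the number of rounds in the second is dominated by a sum of $3+|B_1|/s$ geometric variables. By \ref{R1} and the moment bound for stopped sums of independent variables, $\E(s'/s)^\theta<\infty$.

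By Lemma~\ref{lem:thin} and \ref{R1}, almost surely each landing point of the second sweep is interior to an arc of a single loop or of the outer boundary. So the attempt is regular for all large $N$. By dominated convergence we can fix $N$ such that $\E[(s'/s)^\theta;\text{ not regular}]\le\frac14$, with strict inequalities in the definition of regularity.

By Lemma~\ref{lem:round}, \ref{S} and the uniform integrability given by \ref{R1}, this expectation is at most $\frac12$ in the discrete model when $s$ and $p/s$ are large. We may apply Lemma~\ref{lem:fill} regardless of earlier attempts, because the first sweep removes from the hole all the vertices they touched. By that lemma and \eqref{eq:e}, the attempt is regular and fails with probability at most $2Nu+o(1)$ as $s\to\infty$. On this event $s'\le Ns$, so $u=N^{-1-\theta}/8$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tails}]
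Call an arc $I_0\subset I$ \emph{bad} if $\capa(I_0,\partial S_p\setminus3I)>K_Nt+\eta C_j$. If $|I_0|\ge A_\eta$, start with $B=I_0$ and $s=|I_0|$, and make attempts until one succeeds or $s>|I|/A_0$. Success does not depend on the filling of the hole. So by Lemma~\ref{lem:attempt}, the process $s^\theta$, killed at the first success, is a supermartingale. A success gives a function equal to $1$ on $I_0$ and to $0$ outside $3I$. Hence
$$\P(I_0\text{ is bad})\le(A_0|I_0|/|I|)^\theta .$$

Subdivide $I$ dyadically, stopping at the first length below $2A_\eta$. The number $N_k$ of bad arcs of length $2^{-k}|I|$ satisfies $\E N_k^q\le2^{k(q-1)}\E N_k\le K2^{k(q-\theta)}$, so $\|\sum_kN_k\|_{L^q}\le K$. The arc $I$ is covered by at most $1+2\sum_kN_k$ arcs, each of which is either not bad or shorter than $2A_\eta$. By subadditivity,
$$\|X_{S_p}(I)\|_{L^q}\le K(t+\eta C_j+A_\eta),$$
where $K$ does not depend on $\eta$. Choose $\eta=1/(2K)$ and take the supremum over $p$ and $I$. This gives $C_j\le Kt$, and then the proposition.
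\end{proof}

\subsection{Moment bounds in both models}

\begin{lemma}\label{lem:moments}
For $k\le p$ we have $\|\En_{S_k}(f)\|_{L^{q'}}\le KC_p\|f\|^2$. For a quantum disk $S$ we have $\|\En_S(f)\|_{L^{q'}}\le K\|f\|^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:half} with $m=1$ and Markov's inequality, Proposition~\ref{prop:tails} applies with $j=p$ and $t=KC_p$. Lemma~\ref{lem:half} with $m=q$ then gives the first claim.

For the second we take $\ell=1$, and show that $\P(X_S(I)>K\log y)\le Ky^{-c}$ for all $I$ and all large $y$. Put $s=|I|$. If $s\ge y^{-3}$, this follows from Lemma~\ref{lem:ramp}. Otherwise, consider an untouched boundary arc of length $d$ just to the right of $3I$, starting with $d=ys$. Perform a round whose window is the far half of this arc. We say that it succeeds if it lands beyond $3I$, which has probability at least $c$ as long as $d\ge3s$. If it does not, let $d'\le d/2$ be the length of the part of the near half which remains in the hole, and repeat while $d'\ge3s$.

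By \ref{R1}, $\P(d'<xd,\text{ no success})\le Kx$ whenever $xd\ge s$. Hence for small $a>0$ the process $(s/(d\vee s))^a$, killed at the first success, is a supermartingale. So a success occurs with probability at least $1-Ky^{-a}$. By \ref{R1} again, some jump exceeds $y^2s$ with probability at most $Ky^{-\beta}$. Outside these events, $3I$ lies on the boundary of a single bubble $D$ of perimeter at most $y^2s$. Extension by zero gives $X_S(I)\le X_D(I)$, and we apply Lemma~\ref{lem:ramp} to $D$.
\end{proof}

\section{An exploration with negligible trunks}\label{sec:explo}

This section takes place entirely in the continuum. For $\lambda\in(0,1)$ and $\ep>0$ small, put
$$\Lambda=\log(1/\ep),\qquad\delta=e^{-\Lambda^2},\qquad\delta'=e^{-\Lambda^4}.$$
A \emph{block} in a cell is the following sequence of rounds. The first window has length $\delta$ and is centered at a uniform boundary point. Each later round is performed in the hole left by the previous one, with the next window. The block ends when the window has length at least $\ep$, or when the hole has perimeter less than $\lambda/2$. The \emph{feet} of a block are its first window and its landing points. Its trunks touch the boundary of the cell only at its feet.

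A cell is \emph{active} if its perimeter is at least $\lambda$. The \emph{$(\lambda,\ep)$-exploration} performs blocks in active cells, including the interiors of loops, as long as there are any. We will see that it terminates, and the cells left at the end are called \emph{final}. We start it either from the disk $(\D,\Phi,\Gamma)$, or from the final cells of a preliminary exploration of the same kind with fixed larger parameters. Let $T$ be the union of its trunks, and $T^0$ the union of the preliminary trunks, if any.

\begin{proposition}\label{prop:flat}
Fix $\lambda$. With probability tending to one as $\ep\to0$, for every Lipschitz function $f$ on $\Db$ there is a Lipschitz function $F$, locally constant near $T$ and equal to $f$ near $T^0$, such that
$$\|F-f\|_\infty+\En(F-f)^{1/2}\le\ep^c\Lip f .$$
\end{proposition}

\subsection{The final cells are small}

Let $\cS$ be the $\sigma$-field generated by the processes $(L,R)$ of all the rounds and by the length coordinates of their starting points. By Theorem~\ref{th:msw}, given $\cS$, the final cells $D$ are independent decorated quantum disks. Let $\ell_D$ be their perimeters. Let $\sg_D:\D\to D$ be conformal maps normalized by three typical boundary points, and let $W_D,V_D$ be the corresponding variables of \ref{Q3}. Comparing areas gives $\E\sum_D\ell_D^2\le1$.

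By Koebe's theorem, the image by $\sg_D$ of the ball of center $w$ and radius $(1-|w|)/2$ contains a ball of radius $(1-|w|)|\sg_D'(w)|/8$. We bound its mass from above by \ref{Q3} for $D$, and from below by \ref{Q3} for $\Phi$. This gives
\begin{equation}\label{eq:koebe}
(1-|w|)\,|\sg_D'(w)|\le K\big(WV_D\ell_D^2(1-|w|)^c\big)^c .
\end{equation}
Moreover $\E\sum_{\ell_D\le s}(V_D\ell_D^2)^q\le Ks^{2q-2}$. Integrating \eqref{eq:koebe} along radii, we obtain:

\begin{lemma}\label{lem:small}
For $s\in(0,1)$, outside an event of probability $Ks^c$, all final cells of perimeter at most $s$ have diameter at most $s^c$. The constants do not depend on the parameters of the exploration.
\end{lemma}

\subsection{The blocks are well separated}

Let $T_v$ be the union of the trunks of the block $v$. Let $\Sigma$ be the union of $\partial\D$, of all the trunks and of all the discovered loops. The components of $\Sigma\setminus(T\cup T^0)$ are open arcs of loops or of $\partial\D$, which we call \emph{clean arcs}. A clean arc is \emph{inner} for $v$ if both its ends are in $T_v$ and its length is at most $2\ep$. The other clean arcs with an end in $T_v$ are \emph{outer} for $v$. We use the same words at intermediate times.

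\begin{lemma}\label{lem:blocks}
The exploration terminates almost surely. With probability tending to one as $\ep\to0$:
\begin{enumerate}[label=(\alph*)]
\item there are at most $\ep^{-2}$ rounds, and the sets $T_v$ and $T^0$ are pairwise disjoint;
\item each block has at most $\Lambda^9$ outer arcs, all of length at least $\delta'$;
\item on the boundary of a final cell of perimeter larger than $2\ep$, the inner arcs of any one block have total length at most $\Lambda^4\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{One block.} Consider the logarithm of the window length. Its increments are bounded below, have exponential upper tails by \ref{R1}, and have conditional mean at least $c$ by Lemma~\ref{lem:drift}. So a block has more than $\Lambda^3$ rounds with probability at most $e^{-c\Lambda^3}$. By \ref{R1}, it makes a jump larger than $\sqrt\ep$ with probability $o(1)$.

Fix a small $c_1>0$. Overshoots have exponential tails, so with probability close to one the block has many rounds with window in $[c_1\ep,\ep)$. By \ref{R2} we get two properties.
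\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} With probability at least $\frac34$, a block has a round with window at least $c_1\ep$, and swallows a length $c_1\ep$ on each side of its first window into inactive bubbles.
\item\label{B2} From any intermediate state, with probability at least $c$, it either ends with an inactive hole or swallows a length $c_1\ep$ on each side of its current window into inactive bubbles.
\end{enumerate}

\emph{The number of blocks.} By \ref{B1} and \ref{R2}, each block discovers a loop of length at least $\lambda$ with conditional probability at least $c\ep^\beta$. The expected number of such loops in $\Gamma$ is finite. So the expected number of blocks is at most $K_\lambda\ep^{-\beta}$, and the exploration terminates. A round cuts off an active bubble with at most $K$ times the probability that it discovers such a loop. So the expected number of active bubbles is at most $K_\lambda$. We may therefore assume that there are at most $\ep^{-2}$ rounds, at most $\Lambda^3$ rounds in each block, and at most $\Lambda$ active bubbles. All windows then have length at least $\delta4^{-\Lambda^3}$.

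\emph{The feet are far from earlier trunks.} Let $s\in\{\delta,\delta'\}$. We may assume that the conclusion of Lemma~\ref{lem:thin} holds at scale $s$ for all rounds, preliminary ones included. Each round cuts the existing boundary of a cell into a bounded number of arcs on the boundary of any given descendant. Hence, at any time, the boundary points of a cell which lie on earlier trunks are covered by $\ep^{-K}s^{-b}$ arcs of length $s$. This includes the points touched from the other side of a loop. A first window comes within distance $\delta$ of this set with probability at most $\ep^{-K}\delta^{1-b}$. By \ref{R1}, a landing point comes within distance $\delta'$ of it with probability at most $\ep^{-K}\delta'^{\,1-b}\delta^{-1}4^{\Lambda^3}$. Both bounds decay faster than any power of $\ep$.

So we may assume that each foot, when it is created, lies in a clean arc and at distance at least $\delta'$ from its ends. This proves (a). If a clean arc has its ends in two different sets among the $T_v$ and $T^0$, then its more recent end lies in a foot. This proves the bound on the lengths in (b).

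\emph{Counting arcs.} Consider the time when the block $v$ ends. Each of its outer arcs then ends in one of its feet, or is the last loop it discovered. So there are $O(\Lambda^3)$ of them. Next, consider its inner arcs on the boundaries of cells of perimeter larger than $2\ep$. Such an arc has one of four positions: in the first window; between two feet; in the part of a window swallowed by the last jump of a round; or in the final window, from which we omit the last loop if it is longer than $2\ep$. So these inner arcs are covered by $O(\Lambda^3)$ boundary arcs $A$ of length at most $4\ep$. This proves (c).

Later on, the number of outer arcs of $v$ can exceed the current number of their ends in $T_v$ only through feet falling on inner arcs, and each such foot adds at most two. So it suffices to show that, for each arc $A$ as above, at most $\Lambda^2$ later blocks put a foot on an inner arc in $A$.

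Call \emph{pieces} the maximal sub-arcs of $A$ which lie on the boundary of an active cell and outside the first windows of the later blocks. Put
$$P=\#\{\text{pieces}\}+\frac4{c_1\ep}\,(\text{total length of the pieces}).$$
Initially $P\le K$. Each active bubble adds at most one piece, for a total of at most $\Lambda$. Apart from this, $P$ can increase only when a first window falls in a piece, and then by at most $1$. Consider a block at the time of its first foot in a piece. If this foot is its first window, then by \ref{B1} the block decreases $P$ by at least $1$ with probability at least $\frac34$. If it is a landing point, the same holds with probability at least $c$, by \ref{B2}. In both cases the increment, truncated below at $-1$, has conditional mean at most $-c$. Since $P\ge0$, Azuma's inequality shows that there are more than $\Lambda^2$ such blocks with probability at most $e^{-c\Lambda^2}$. A union bound over $v$ and $A$ proves (b).
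\end{proof}

\subsection{Flattening functions near the trunks}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
All statements below hold with probability tending to one. For each block $v$, define $u_v$ on $\Sigma$ as follows. It equals $1$ on $T_v$ and on the inner arcs of $v$. On an outer arc, it decreases linearly from $1$ to $0$ over a length $\delta'/2$, starting from each end which lies in $T_v$. It vanishes elsewhere. Extend it harmonically to the final cells. Then $u_v$ is continuous on $\Db$, and $\sum_vu_v\le1$ by the maximum principle. So the sets $O_v=\{u_v>\frac12\}$ are disjoint.

\emph{The energy of $u_v$.} The function $u_v$ is constant on all but $O(\Lambda^9)$ cells. These cells are determined by $\cS$, so by a union bound $W_D\le e^{\Lambda^2}$ for all of them and all $v$. Lemmas~\ref{lem:ramp} and~\ref{lem:blocks}(b) give
\begin{equation}\label{eq:uv}
\En(u_v)\le\Lambda^K .
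\end{equation}
Here $u_v\in H^1(\D)$. Indeed, almost every horizontal or vertical line meets the outer arcs in a set of zero quantum length. So $u_v$ maps the intersection of the line with $\Sigma$ to a null set, and is therefore absolutely continuous on the line.

\emph{The area of $\bigcup_vO_v$.} We claim that every $z\in O_v$ is within distance $\ep^c$ of $\Sigma$. Let $z=\sg_D(w)$ lie in a final cell $D$, and let $a>0$ be small. If $\ell_D\le\ep^a$, use Lemma~\ref{lem:small}. There are at most $\ep^{-3a}$ other cells, so $W_D\le\ep^{-1/4}$ for all of them if $a$ is small enough. On the boundary of such a cell, by Lemma~\ref{lem:blocks}, the support of $u_v$ consists of at most $\Lambda^K$ arcs of length at most $\ep^{1/2}\ell_D$. By \ref{Q3}, its preimage in $\partial\D$ has Lebesgue measure at most $\ep^c$. This preimage has harmonic measure at least $\frac12$ from $w$, so $1-|w|\le K\ep^c$. The claim now follows from \eqref{eq:koebe}.

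Only loops of length at least $\lambda$ are explored from inside, and their generations are bounded by a finite random variable which does not depend on $\ep$. So \ref{Q5} gives
\begin{equation}\label{eq:area}
\sum_v\Area(O_v)\le\ep^c .
\end{equation}

\emph{The function $F$.} Let $U$ be one of the finitely many components of $\{u_v>\frac34\}$ which meet $T_v$. For $t\in(\frac12,\frac34)$, the component of $\{u_v>t\}$ containing $U$ has small area. Hence its boundary in $\D$ has length at least $c\diam U$. By the coarea formula and Cauchy--Schwarz,
$$(\diam U)^2\le K\Area(O_v)\,\En(u_v).$$
Pick $z_U\in U$, put $\chi_U=\big(1\wedge(8u_v-6)\big)\mathbf 1_U$, and define
$$F=f+\sum_U\chi_U\cdot\big(f(z_U)-f\big).$$
The sets $U$ are disjoint. So $F$ is locally constant near $T$, it equals $f$ near $T^0$, and
$$\|F-f\|_\infty^2+\En(F-f)\le K(\Lip f)^2\sum_v\Area(O_v)\big(1+\En(u_v)^2\big).$$
By \eqref{eq:uv} and \eqref{eq:area}, this is at most $\ep^c(\Lip f)^2$. Finally, mollifying the functions $\chi_U$ makes $F$ Lipschitz without affecting these properties.
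\end{proof}

\section{Comparison of the discrete and continuous energies}\label{sec:comp}

In this section we construct the coupling of Theorem~\ref{th:main}.

\begin{proposition}\label{prop:coupling}
There are a coupling of $(M_p)$ with $(\Phi,\Gamma)$ and orientation-preserving homeomorphisms $\varphi_p:S_p\to\Db$, constructed without using the three marked points, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\varphi_p$ maps the uniform measure on $\partial S_p$ to $\nu$. For each $\cL\in\Gamma$, with probability tending to one, $\varphi_p^{-1}(\cL)$ is a loop of the same generation and of length $2\lfloor p\nu(\cL)\rfloor$, on which $\varphi_p$ is linear in the length coordinates. The largest diameter of the image of a loop which is not mapped in this way onto a loop of $\Gamma$ tends to $0$ in probability.
\item For every smooth real function $f$ on $\Db$ there are continuous functions $F_p$ on $S_p$ such that, in probability,
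$$\|F_p-f\circ\varphi_p\|_\infty\to0\qquad\text{and}\qquad\En(F_p)\le KC_p\big(\En(f)+o(1)\big).$$
\item There are probability kernels $\mathsf K_p$, which associate with a decorated quantum disk a discrete surface and a homeomorphism from it onto the disk, with the following property. Let two loops of $\Gamma$ with disjoint interiors $U,U'$ be chosen as a function of $(\Phi,\Gamma)$. The conditional law given $(\Phi,\Gamma)$ of the parts of $(S_p,\varphi_p)$ over $U$ and $U'$ is at total variation distance $o(1)$, in probability, from $\mathsf K_p(U,\Phi,\Gamma)\otimes\mathsf K_p(U',\Phi,\Gamma)$.
\end{enumerate}
\end{proposition}

In (iii), the kernel sees its argument only modulo conformal maps. The construction has five parameters $\lambda_1,\ep_1,\lambda_2,\ep_2,\sigma$, chosen small in this order. They are kept fixed as $p\to\infty$ until the last step.

\subsection{The coupling and the homeomorphisms}

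Run the $(\lambda_1,\ep_1)$-exploration, and then the $(\lambda_2,\ep_2)$-exploration. We call these the first and second \emph{stages}. The interior of each discovered loop receives a fresh uniform origin for its length coordinate. Let $\cS$ be the $\sigma$-field of the length data of both stages, these origins included.

Reproduce the rounds one after the other in the discrete model by Lemma~\ref{lem:round}, starting each from the same relative position in the corresponding cell. Should that cell be missing or too small, which has vanishing probability, skip the round and its descendants. At the end, fill all the discrete cells with Boltzmann maps, independently of each other and of $(\Phi,\Gamma)$. Given the past, each discrete round has the law of a peeling round. So the resulting map has the law of $M_p$.

Call \emph{explored} the curve $\partial\D$ and each loop inside which a round was performed. The \emph{layer} of an explored loop $\cL$ consists of the rounds performed inside $\cL$ and outside its children. Its \emph{pockets} are the final bubbles and holes produced by these rounds. Remove the trunks of the layer from $\cL$ and from its discovered children. What remains is a family of open arcs, each of which borders exactly one pocket. In each such arc of length larger than $3\sigma$, the points at distance at least $\sigma$ from the ends form a \emph{gate}. There are finitely many gates.

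In each pocket which has a gate, draw a star joining an interior point to the midpoints of its gates. These stars and the loops they meet form a finite plane graph. The \emph{scaffold} of $\cL$ is the connected component of $\cL$ in this graph. Its faces inside $\cL$, other than interiors of loops, are its \emph{regions}. Going around a region, we meet alternately arcs of loops and arcs of boundaries of pockets, each joining two consecutive gates. Their union is connected, and we call it the \emph{rim} of the region. We \emph{retain} $\partial\D$ and, recursively, the loops and pockets in the scaffolds of retained explored loops. All this combinatorial structure is determined by $\cS$.

By \ref{S}, with probability tending to one, all the gates have discrete counterparts, in the same cyclic orders on the loops and on the pockets. Drawing stars in the thickenings of the discrete pockets, and continuing them across the rings, we obtain the same plane graphs in $S_p$.

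We now define $\varphi_p$ from the inside out. The interior of a retained loop which is not explored is mapped onto the corresponding continuous cell, linearly in length on the boundary. For an explored loop, we use the homeomorphisms already built for the children in its scaffold, and the linear map on the loop itself. We map stars to stars, and extend to the regions. This is possible by the Schoenflies theorem, since the scaffold is connected. All the choices made inside a loop are functions of the data inside that loop, viewed modulo conformal maps. If the two scaffolds of a loop differ, we use an arbitrary homeomorphism with linear boundary values.

A \emph{system of traces} consists of continuous functions on the retained loops and on the boundaries of the retained pockets, which agree along the gates and are constant on each rim. It gives a function $f_D$ on the boundary of each retained final cell $D$.

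\subsection{Averaging over the continuous cells}

The restriction of a smooth function $f$ to $\partial D$ depends on the conformal structure of $D$, so Lemma~\ref{lem:moments} does not bound its $H^{1/2}$ seminorm. We replace it by a conditional expectation, to which \eqref{eq:pairing} can be applied.

\begin{lemma}\label{lem:average}
Let $f$ be smooth and let $\eta,\eta'>0$. If the five parameters are chosen successively small enough, then the following holds with probability at least $1-K\eta$. All regions and all final cells of both stages have diameter at most $K\eta$. Moreover, there is a system of smooth traces, constant near the ends of the gates and uniformly within $K_f\eta$ of $f$, such that
$$\sum_D\|f_D\|^2\le K(\En(f)+\eta),\qquad\max_D\|f_D\|^2\le\eta' .$$
\end{lemma}

\begin{proof}
\emph{First stage.} Choose $\lambda_1$ and $\ep_1$ by Lemma~\ref{lem:small} and Proposition~\ref{prop:flat}, applied to $f$ and to the identity map of $\Db$. Let $F^1$ be the resulting approximation of $f$. The approximation of the identity is constant on each trunk. So, with probability at least $1-\eta$, all trunks and final cells of the first stage have diameter at most $\eta$.

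Let $\Xi$ be the list of the starting points in $\Db$ of the first-stage rounds, rounded to the grid $\eta\mathbb Z^2$. It takes countably many values, and its law does not depend on the second stage. Each first-stage cell touches the trunk of the round which created it. Hence, on the above event, the pair $(\cS,\Xi)$ determines the position of every point of every loop and cell boundary up to an error $K\eta$.

\emph{Second stage.} Let $\chi>0$, to be chosen. Choose $\lambda_2$ and $\ep_2$, and apply Proposition~\ref{prop:flat} to $F^1$ and to the approximate identity. With probability at least $1-K\eta$, we get a function $F$ which is locally constant near all the trunks of both stages and satisfies
\begin{equation}\label{eq:F}
\|F-f\|_\infty\le\eta,\qquad\En(F)\le\En(f)+\eta,\qquad\max_D\En(F;D)\le\chi .
\end{equation}
The last bound holds because $F^1$ is Lipschitz, the final cells are small, and $\En(F-F^1)$ is small.

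By compactness, for $\sigma$ small, $F$ is locally constant on the rims and within distance $\sigma$ of the ends of the gates. So it defines a system of traces $(F_D)$. The same is true of the approximate identity, so the rims have diameter at most $K\eta$. The boundary of a region lies in the union of its rim and of the closures of adjacent pockets, so the regions have diameter at most $K\eta$ as well. Let $\mathsf G$ be the event that all these properties hold.

\emph{Averaging.} For each value $\xi$ of $\Xi$, put $\pi_\xi=\P(\mathsf G,\,\Xi=\xi\mid\cS)$. Since $\Xi$ lies in a finite set with probability at least $1-\eta$, there is $\pi_0>0$, depending only on the first stage, such that $\P(\mathsf G,\,\pi_\Xi<\pi_0)\le2\eta$. Fix $\xi$, and work on the event $\pi_\xi\ge\pi_0$. Let $\widetilde\E$ be the conditional expectation given $\cS$ and the event $\mathsf G\cap\{\Xi=\xi\}$.

The constraints on a system of traces are linear and $\cS$-measurable, so $\widetilde\E$ preserves them. They are also preserved by convolution, in the length coordinate, with an even smooth probability density $\zeta$ supported in $[-\sigma/2,\sigma/2]$. We put
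$$f_D=\zeta*\widetilde\E F_D ,$$
and use this system on the event $\mathsf G\cap\{\Xi=\xi\}$. On this event it is within $K_f\eta$ of $f$, because $F$ is within $K_f\eta$ of a function of $(\cS,\Xi)$.

Let $w_D=\|f_D\|^2$ and $w=\sum_Dw_D$. Let $\phi_D$ be the convolution of $\zeta$ with the conjugate function of $f_D$ in the length coordinate. It is smooth and $\cS$-measurable, $\|\phi_D\|^2\le w_D$, and $2\pi w_D=\widetilde\E\int F_D\,\dd\phi_D$. By \eqref{eq:pairing},
\begin{equation}\label{eq:dual}
2\pi w_D\le\widetilde\E\big[\En(F;D)^{1/2}\,\En_D(\phi_D)^{1/2}\big].
\end{equation}
Given $\cS$, the variables $\En_D(\phi_D)$ are independent, and their $L^{q'}$ norms are at most $Kw_D$ by Lemma~\ref{lem:moments}. In particular $\widetilde\E\En_D(\phi_D)\le Kw_D/\pi_0$, so \eqref{eq:F} and \eqref{eq:dual} give $w_D\le K\chi/\pi_0$. By the inequality of von Bahr \& Esseen \cite{vBE} and H\"older's inequality,
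$$\widetilde\E\sum_D\En_D(\phi_D)\le Kw+K\pi_0^{-1/q'}\Big(\sum_Dw_D^{q'}\Big)^{1/q'}\le Kw+K\pi_0^{-1}w^{1/q'}\chi^{1-1/q'} .$$
Take $\chi$ small in terms of $\pi_0,\eta,\eta'$. Then $\max_Dw_D\le\eta'$, and either $w\le\eta$ or the last display is at most $Kw$. In the second case we sum \eqref{eq:dual} over $D$ and apply Cauchy--Schwarz, to get $w^2\le K(\En(f)+\eta)w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Take the system of Lemma~\ref{lem:average}. Define $G$ on the discrete explored surface by using the traces on the rings of the retained loops, and elsewhere in each region the constant value on its rim. With probability tending to one, $G$ is a datum of scale $p$ and tight complexity. By \ref{S}, its rescaled restrictions to the retained final cells converge in $C^2$ to the $f_D$. On the other cells they are constant.

Let $F_p$ be given by Lemma~\ref{lem:fill}. The map $\varphi_p$ sends regions to regions, and sends the thickening of a retained pocket into the closures of the regions adjacent to its star. Since regions and cells are small, $\|F_p-f\circ\varphi_p\|_\infty\le K_f\eta$. The fillings are independent of $G$ given their perimeters, which are less than $2p$. So Lemma~\ref{lem:moments} and \cite{vBE} show that, for $\eta'$ small and $p$ large,
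$$\En(F_p)\le KC_p(\En(f)+\eta)$$
with probability at least $1-K\eta$.

The same parameters can be used for finitely many $f$. Take a sequence of functions which is dense in $C^1(\Db)$, and let the parameters depend on $p$ and decrease slowly enough. This gives (ii).

A loop which is not retained lies in the closure of a region or of a final cell, in the continuum. In the discrete model its image lies in such a set or in the regions around one star. So it is small in both cases. With Lemma~\ref{lem:round}, this gives (i).

Finally, with probability tending to one, the two loops in (iii) are discovered in the first stage, are retained, and have discrete lengths $2\lfloor p\nu(\cL)\rfloor$. This event depends only on $(\Phi,\Gamma)$ and on the construction outside the two loops. On it, the constructions inside them use independent randomness, and each depends only on the decorated quantum disk enclosed. This is (iii).
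\end{proof}

\section{Convergence towards the decorated quantum disk}\label{sec:conv}

We work with the coupling of Proposition~\ref{prop:coupling}. We first prove an isotropy statement and a compactness statement. We then use them twice: to bound $C_p$, and to identify the limit of $\psi_p\circ\varphi_p^{-1}$.

\subsection{No direction is preferred}

For a topological rectangle $\sQ\subset\D$ with two distinguished opposite sides, let $\capa_p(\sQ)$ be the least energy of a function on $\varphi_p^{-1}(\sQ)$ equal to $0$ and $1$ on these sides. If $\sQ^*$ is the same rectangle with the other two sides distinguished, then
\begin{equation}\label{eq:recip}
\capa_p(\sQ)\,\capa_p(\sQ^*)=1 .
\end{equation}
For $z\in\D$, let $\sg$ be the conformal map from $\D$ onto the interior of the loop of generation $k$ around $z$, with $\sg(0)=z$ and $\sg'(0)>0$. Let $\sQ=\sg(e^{i\vartheta}[-r,r]^2)$, the distinguished sides being the images of those perpendicular to $e^{i\vartheta}$. We put
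$$Y_{p,r,k}(z,\vartheta)=\operatorname{sign}\big(1-\capa_p(\sQ)\big).$$

\begin{lemma}\label{lem:iso}
For every bounded measurable function $\phi$ on $\D\times[0,2\pi)$,
$$\lim_{k\to\infty}\limsup_{r\to0}\limsup_{p\to\infty}\E\Big[\Big(\int\phi\,Y_{p,r,k}\Big)^2\Big]=0 .$$
\end{lemma}

\begin{proof}
Fix $k$ and two pairs $(z,\vartheta)$ and $(z',\vartheta')$ with $z\ne z'$. Let $Y,Y'$ be the corresponding signs and $\sQ,\sQ'$ the rectangles. Let $\mathsf A$ be the event that $z$ and $z'$ lie in different loops of generation $k$. By \ref{Q5}, $\P(\mathsf A)\to1$ as $k\to\infty$. So it suffices to show that $\limsup_p|\E[YY';\mathsf A]|\to0$ as $r\to0$.

Let $U$ be the interior of the outermost loop around $z$ contained in $\sg(B(0,\sqrt r))$, and define $U'$ likewise. With probability tending to one as $r\to0$ we have $\sQ\subset U$ and $\sQ'\subset U'$. Indeed, the logarithms of the conformal radii of the nested loops form a random walk, and their shapes seen from the previous loop are independent and identically distributed. By Proposition~\ref{prop:coupling}(iii), on this event and on $\mathsf A$,
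$$\E[YY'\mid\Phi,\Gamma]=y_p(U,\Phi,\Gamma,\sQ)\,y_p(U',\Phi,\Gamma,\sQ')+o(1).$$
Here $|y_p|\le1$, and $y_p$ depends on its argument only modulo conformal maps. By \eqref{eq:recip}, it changes sign when $\sQ$ is replaced by $\sQ^*$.

Condition on the domain $\sg(\D)$ and on the loops and the field outside it. This fixes the second factor. Pull the inside back by $\sg$. The loops become a nested CLE in $\D$. By \ref{Q1}, the field becomes an independent zero-boundary Gaussian free field plus a harmonic function, which includes the term $(\frac2\gamma+\frac\gamma2)\log|\sg'|$. By the Cameron--Martin theorem, replacing this harmonic function by its value at $0$ changes the law of the field in $B(0,\sqrt r)$ by $o(1)$ in total variation as $r\to0$. After this replacement the law is invariant under the rotation by $\pi/2$, which exchanges $\sQ$ and $\sQ^*$. So the conditional expectation of the first factor tends to $0$ as $r\to0$, uniformly in $p$.
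\end{proof}

We use the lemma in the following way. Suppose that some random variables converge in law along a subsequence, and realize the convergence almost surely by Skorokhod's theorem.
\begin{enumerate}[label=($*$)]
\item\label{star} Let $\mathcal A\subset\D\times[0,2\pi)$ be a random set determined by the limit. Suppose that, for every $k$, $Y_{p,r,k}\to1$ in measure on $\mathcal A$ as $p\to\infty$ and then $r\to0$. Then $\mathcal A$ is almost surely a null set.
\end{enumerate}
Indeed, $\E\int_{\mathcal A}Y_{p,r,k}$ then tends to the expected measure of $\mathcal A$. It also tends to $0$ by Lemma~\ref{lem:iso}, since $\mathbf 1_{\mathcal A}$ can be approximated in $L^1$ by finite sums of products of a bounded random variable and a deterministic function. To check the hypothesis we may think of $\sQ$ as a Euclidean square. By Koebe's theorem, it is within distance $Kr^2\sg'(0)$ of the square $z+\sg'(0)e^{i\vartheta}[-r,r]^2$, and the law of $\sg'(0)$ does not depend on $p$.

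\subsection{Compactness}

\begin{lemma}\label{lem:compact}
Let $w_p$ be one of the following functions on $S_p$:
\begin{enumerate}[label=(\alph*)]
\item the map $\psi_p$;
\item on some event, the harmonic function with values $0$ and $1$ on two disjoint boundary arcs, fixed in the rescaled length coordinate, and Neumann conditions elsewhere; off this event, the function $0$.
\end{enumerate}
Suppose that $C_p\En(w_p)$ is bounded by a deterministic constant. Then the functions $w_p\circ\varphi_p^{-1}$ are tight for the uniform topology on $\Db$. Every subsequential limit $w$ lies in $H^1_{\mathrm{loc}}(\D)$ and is differentiable almost everywhere.
\end{lemma}

\begin{proof}
Let $m_p$ be the image by $\varphi_p$ of the measure $C_p|\nabla w_p|^2$, whose mass is bounded. Let $f$ be smooth, equal to $1$ on $B(z,r)$ and to $0$ outside $B(z,r')$, with $r'$ small. Let $F_p$ be given by Proposition~\ref{prop:coupling}(ii); we may assume that it is smooth. For almost every $t\in(\frac13,\frac23)$, the level set $\{F_p=t\}$ contains a closed curve or a crosscut which separates $\varphi_p^{-1}(B(z,r))$ from the complement of $\varphi_p^{-1}(B(z,r'))$. By the coarea formula and Cauchy--Schwarz, one of these curves satisfies
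$$\Big(\int|\dd w_p|\Big)^2\le K\big(\En(f)+o(1)\big)\,m_p(B(z,r')).$$
On the side of the curve containing $\varphi_p^{-1}(B(z,r))$, the oscillation of $w_p$ is at most $K\int|\dd w_p|$. For a closed curve this is the maximum principle. For a crosscut in case (a), it holds because the other side contains two of the three marked points. In case (b), it is the maximum principle for the mixed problem, since our side contains neither of the two arcs entirely.

With a logarithmic cutoff we have $\En(f)\le K/\log(r'/r)$. Letting $z$ range over a finite net gives tightness. Taking instead $r'=2r$, we see that a joint limit $(w,m)$ satisfies
$$\operatorname{osc}\big(w;B(z,r)\big)^2\le K\,m\big(B(z,3r)\big)$$
for all small interior balls, first rational and then arbitrary. Integrating in $z$ bounds the difference quotients of $w$ in $L^2_{\mathrm{loc}}$. Since $m$ has a finite density at almost every point, Stepanov's theorem gives the differentiability.
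\end{proof}

\subsection{The capacities are bounded}

\begin{proposition}\label{prop:bounded}
We have $\sup_pC_p<\infty$.
\end{proposition}

\begin{proof}
Suppose that $C_p\to\infty$. Fix $a>0$ and an arc $I$ in the rescaled length coordinate. On the event $X_{S_p}(I)\ge aC_p$, let $w_p$ be the function of Lemma~\ref{lem:compact}(b) for the two components of $3I\setminus I$. By reciprocity, $\En(w_p)=1/X_{S_p}(I)\le1/(aC_p)$, so the lemma applies. Let $w$ be a subsequential limit.

Let $\mathcal A$ be the set of pairs $(z,\vartheta)$ such that $w$ is differentiable at $z$, $\nabla w(z)\ne0$, and $e^{i\vartheta}$ makes an angle less than $\pi/8$ with $\nabla w(z)$. For such a pair and $r$ small, the values of $w$ on the two distinguished sides of $\sQ$ are separated by a positive gap. Using $w_p$ as a test function, we get $\capa_p(\sQ)\to0$. So $\mathcal A$ is null by \ref{star}, and $w$ is constant. But $w_p$ takes both values $0$ and $1$ on our event. Hence the probability of this event tends to $0$.

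Thus $X_{S_p}(I)/C_p\to0$ in probability for every $I$. In \eqref{eq:e}, the arcs of relative length at most $2^{-k}$ contribute at most $K2^{-k}C_p$ in expectation. It follows that $\En_{S_p}(\ee)/C_p\to0$ in probability. Since $C_p$ is non-decreasing and unbounded, Proposition~\ref{prop:tails} applies with some $t=o(C_j)$. It gives $C_j=o(C_j)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

For the volume we need one more known result. Let $N_p$ be the number of vertices of $M_p$.

\begin{citetheorem}[\cite{Bud18,ADH}]\label{th:volume}
In the dilute phase, $\E N_p\sim\mathsf vp^2$ for some $\mathsf v>0$, and $N_p/(\mathsf vp^2)$ converges in law to a variable with mean one. In particular, these variables are uniformly integrable.
\end{citetheorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The coupling does not use the three marked points of the quantum disk. So their preimages by $\varphi_p$ are independent uniform points of $\partial S_p$, and we use them to normalize $\psi_p$. The homeomorphisms $\Psi_p=\psi_p\circ\varphi_p^{-1}$ of $\Db$ then fix the cube roots of unity.

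\emph{The embedding.} Since $\En(\psi_p)=2\pi$, Proposition~\ref{prop:bounded} allows us to apply Lemma~\ref{lem:compact}(a). Let $\Psi$ be a subsequential limit of $\Psi_p$. Suppose that $\Psi$ is differentiable at $z$, and that its differential has singular values $s_1>s_2\ge0$. The number $\capa_p(\sQ)$ is at most the area of $\Psi_p(\sQ)$ divided by the squared distance between its distinguished sides. If $e^{i\vartheta}$ is close to the most stretched direction, this ratio is close to $s_2/s_1<1$ for $r$ small and $p$ large. By \ref{star}, we have $s_1=s_2$ almost everywhere.

The differential cannot reverse orientation, because $\Psi$ is a uniform limit of orientation-preserving homeomorphisms. So $\bar\partial\Psi=0$ almost everywhere, and since $\Psi\in H^1_{\mathrm{loc}}$, it is holomorphic. It is continuous on $\Db$, maps the circle to itself with degree one, and fixes three of its points. Hence it is the identity, and
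$$\sup_{S_p}|\psi_p-\varphi_p|\xrightarrow[p\to\infty]{}0\qquad\text{in probability}.$$
Assertions (ii) and (iii) now follow from Proposition~\ref{prop:coupling}(i).

\emph{The volume.} Let $\Gamma_k$ be the set of loops of generation $k$. Recall that $\E\sum_{\cL\in\Gamma_k}\nu(\cL)^2=1$, and that $\max_{\Gamma_k}\nu(\cL)\to0$ as $k\to\infty$. By Theorem~\ref{th:volume} and Fatou's lemma, the discrete counterparts of finitely many loops of $\Gamma_k$ surround all but an arbitrarily small fraction of the expected volume. Given the lengths of the loops of generation $k$, the volumes inside them are independent, and uniformly integrable after normalization. This holds in both models, by the gasket decomposition and by \ref{Q4}. By the law of large numbers, both $N_p/(\mathsf vp^2)$ and $\mu(\D)/\E\mu(\D)$ are therefore close in probability to $\sum_{\cL\in\Gamma_k}\nu(\cL)^2$, when $p\to\infty$ and then $k\to\infty$. So $p^{-2}N_p\to\mathsf a\mu(\D)$, with $\mathsf a=\mathsf v/\E\mu(\D)$.

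The same argument applies inside each loop $\cL\in\Gamma$, the loops being labeled by genealogy and rank of length as in \cite{CCM}. Thus the number of vertices inside $\cL_p$, divided by $p^2$, converges to $\mathsf a$ times the mass surrounded by $\cL$. The loops of $\Gamma_k$ surround all the mass of $\mu$, and their largest diameter tends to $0$ as $k\to\infty$. This proves (i).
\end{proof}

\end{document}
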